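\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bL}{\mathbb L}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\rel}{\operatorname{rel}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Br}{\mathrm{Br}}

\title[Rank, rel and reflection groups]{Rank, Rel and Reflection Groups in Strata of Abelian Differentials}
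\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an invariant subvariety $\cM$ of a stratum $\cH(k_1,\ldots,k_n)$ has rank at most $\rel(\cM)+1+\sum_i\lfloor k_i/2\rfloor$. This strengthens a theorem of Yang, and none of the terms $\lfloor k_i/2\rfloor$ can be lowered. We also classify the invariant subvarieties whose rank exceeds the total order of the multiple zeros by at least two, and in particular all those of rank at least two in principal strata. They are loci of covers of strata of Abelian or quadratic differentials, or of one of two exceptional rank two subvarieties, which we construct in genus four and five.
\end{abstract}

\maketitle

\section{Introduction}
A \emph{translation surface} $(X,\omega)$ consists of a closed Riemann surface and a holomorphic one form on it that is not identically zero. Fixing the genus $g\ge2$ and the orders $k_1,\ldots,k_n$ of the zeros defines a \emph{stratum} $\cH(k_1,\ldots,k_n)$, called \emph{principal} if every $k_i$ equals one. For a stratum $\cQ(\kappa)$ of quadratic differentials that are not squares, $\widetilde\cQ(\kappa)$ denotes the locus of their holonomy double covers.

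Let $\Sigma$ be the set of zeros of $\omega$. The class of $\omega$ in $H^1(X,\Sigma;\bC)$ provides local \emph{period coordinates} on the stratum. An \emph{invariant subvariety} is the closure of a $\mathrm{GL}^+(2,\mathbb R)$ orbit. It is cut out by real linear equations in period coordinates \cite{EM18,EMM15}, and it is algebraic \cite{FilipMHS}. If $T$ is a tangent space of an invariant subvariety $\cM$ and $p$ is the map from relative to absolute cohomology, then $\rk(\cM)=\frac12\dim p(T)$ and $\rel(\cM)=\dim(T\cap\ker p)$.

Yang recently proved that $\rk(\cM)\le\rel(\cM)+1+\sum_i(k_i-1)$ \cite[Theorem~1.1]{Yang}. Our first result replaces each term of this sum by its optimal value.

\begin{theorem}\label{thm:main}
Every invariant subvariety $\cM$ of $\cH(k_1,\ldots,k_n)$ satisfies
\[
\rk(\cM)\le\rel(\cM)+1+\sum_{i=1}^n\Bigl\lfloor\frac{k_i}2\Bigr\rfloor .
\]
\end{theorem}

This is stronger than Yang's inequality as soon as some $k_i$ is at least three. Equality is attained in every stratum in which each odd order occurs an even number of times. Consequently, no bound of the form $\rel(\cM)+1+\sum_if(k_i)$ holds with $f(k)<\lfloor k/2\rfloor$ for even one value of $k$ (Remark~\ref{rem:sharp}).

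In principal strata the two inequalities agree, and there we replace the inequality by a classification. We call $\cM$ a \emph{locus of covers} of an invariant subvariety $\cN$ if some surface with dense orbit in $\cM$ is a translation cover, possibly of degree one, of a surface with dense orbit in $\cN$. We call $\cN$ \emph{standard} if it is a component of a stratum or of some $\widetilde\cQ(\kappa)$.

Two subvarieties that are not standard appear in the classification. Let $X$ be the holonomy double cover of a surface in $\cQ(4,1,-1)$ or in $\cQ(4,4)$, so that $X$ has genus $g=4$ or $g=5$ respectively. The holomorphic one forms on $X$ that are negated by the deck involution form a plane. Let $\cE_g\subset\cH(1^{2g-2})$ be the closure of the set of all pairs $(X,\omega)$, where $X$ is such a cover and $\omega$ is a form in this plane with simple zeros.

\begin{theorem}\label{thm:examples}
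For $g=4,5$, the locus $\cE_g$ is an invariant subvariety of rank two and rel $g-2$. It is not a locus of covers of a standard subvariety.
\end{theorem}

\begin{theorem}\label{thm:class}
Let $\cM$ be an invariant subvariety of $\cH(k_1,\ldots,k_n)$ with
\[
\rk(\cM)\ge2+\sum_{k_i\ge2}k_i .
\]
Then $\cM$ is a locus of covers of a standard subvariety, of $\cE_4$, or of $\cE_5$.
\end{theorem}

The sum is empty for a principal stratum, which gives the following.

\begin{corollary}\label{cor:principal}
Let $\cM$ be an invariant subvariety of rank $r\ge2$ in the principal stratum of genus $g$.
\begin{enumerate}
\item $\cM$ is a locus of covers of $\cH(1^{2r-2})$, of a component of some $\widetilde\cQ(2^a,-1^b)$, of $\cE_4$, or of $\cE_5$. The last two cases require $r=2$.
\item Equality holds in Theorem~\ref{thm:main} if and only if $\cM$ is a locus of covers of the hyperelliptic locus in $\cH(1^{2r-2})$ and has the same dimension as that locus.
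\item If $r<g$, then $\rel(\cM)\le\max\{g-1,\,2g-2r-1\}$.
\end{enumerate}
\end{corollary}

The last bound is attained for all $2\le r<g$. For $2\le r\le g-2$ it improves the bound $\rel(\cM)\le2g-2-r$ given by \cite[Theorem~1.4]{Yang}. Our results do not determine the maximum of $\rk-\rel$ in nonprincipal strata whose odd orders cannot be paired, and they do not classify subvarieties of rank one.

Invariant subvarieties of rank at least two were previously classified in genus two \cite{McM07}, in genus three (see \cite{AN20}), in hyperelliptic components \cite{Api18} and in $\cH(6)$ (see \cite{SY26}). Mirzakhani and Wright proved that those of rank $g$ are components of strata or hyperelliptic loci, and hence standard \cite[Theorem~1.1]{MW18}. Apisa and Wright proved that those of rank at least $g/2+1$ are standard, and asked whether all those of rank at least three arise from strata by covering constructions \cite{AW23}. Theorem~\ref{thm:class} gives a positive answer in its range, which includes all principal strata. The possible positions of the branch points are the subject of \cite{AW21} and are not studied here. The exceptional rank two examples of \cite{MMW17,EMMW20}, and the conjectural example of \cite{DR21}, have rel zero. We know of no earlier exceptional example of higher rank with positive rel.

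The proof of Theorem~\ref{thm:main} follows Yang's strategy of producing rel vectors from a quadratic residue map. What is new is that the map is defined on a larger space, using deformations that change the Riemann surface. Theorem~\ref{thm:examples} uses the method of \cite{MMW17}, in which the dimension of an algebraic family is matched with that of a linear space containing its periods. Theorem~\ref{thm:class} rests on a linear system attached to $\cM$; Benirschke earlier used a linear system to bound the rank of totally geodesic subvarieties \cite{Ben23}. We decompose forms on a branched cover according to its monodromy, as in the theory of spectral covers \cite{Don93}, and one step is modeled on the converse of Abel's theorem \cite{Gri76}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
Let $x=(X,\omega)$ be a smooth point of $\cM$, with zeros $z_1,\ldots,z_n$ of orders $k_1,\ldots,k_n$. Put
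\[
T=T_x\cM,\qquad W=T\cap\ker p,\qquad A=p(T)\cap H^{1,0}(X),
\]
and write $r$ and $s$ for the rank and rel. Near $x$ we identify cohomology groups by parallel transport, so that $T$ and $W$ are constant. A function $c\colon\Sigma\to\bC$ defines a class $[c]\in\ker p$, namely the relative class of the differential of any smooth extension of $c$. This identifies $\ker p$ with the functions on $\Sigma$ modulo constants. The relative class of a holomorphic one form $\alpha$ is denoted by $\widetilde\alpha$.

We use two theorems of Filip. First, $p(T)=A\oplus\overline A$ at every point \cite{FilipKZ}, so the spaces $A$ form a vector bundle of rank $r$. Second, the splitting theorem of \cite{FilipMHS} gives, as explained in \cite[Lemma~2.1]{Yang},
\begin{equation}\label{eq:Filip}
\widetilde\alpha\in T\qquad\text{for all }\alpha\in A.
\end{equation}

Every class in $H^1(X,\Sigma;\bC)$ is represented by a closed smooth form $\theta$ that vanishes near $\Sigma$. For small $t$, the form $\omega+t\theta$ is holomorphic for a unique complex structure on the underlying surface. The resulting translation surface has zero set $\Sigma$ and period coordinates $\widetilde\omega+t[\theta]$; see \cite{KW22} or \cite[Lemma~3.2]{Yang}.

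Set
\[
E=\sum_i\lfloor k_i/2\rfloor z_i,\qquad V=A\cap H^0(X,K_X(-E)).
\]
For $\alpha\in V$, the form $\alpha^2/\omega$ has at most simple poles, and these lie at zeros of odd order. Define a function $Q(\alpha)$ on $\Sigma$ by
\[
Q(\alpha)(z_i)=\frac{2}{k_i+1}\Res_{z_i}\frac{\alpha^2}{\omega}.
\]

\begin{proposition}\label{prop:Q}
The class $[Q(\alpha)]$ lies in $W$ for all $\alpha\in V$.
\end{proposition}

\begin{proof}
Choose a smooth function $b$ on $X$ that equals $\int_{z_i}^z\alpha$ near each $z_i$, and put $\theta=\alpha-db$. This form vanishes near $\Sigma$. Since $b|_\Sigma=0$, it represents $\widetilde\alpha$, which lies in $T$ by \eqref{eq:Filip}. Thus $\omega+t\theta$ defines a path in $\cM$ for small real $t$.

Extend $\alpha$ to a smooth section $\alpha_t$ of the bundle $A$ along this path. We view $\alpha_t$ as a smooth family of closed forms on the fixed underlying surface, and let $\dot\alpha$ be its derivative at $t=0$. By \eqref{eq:Filip}, the relative class of each $\alpha_t$ lies in $T$. Hence so does the relative class $[\dot\alpha]$.

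Let $f=\alpha/\omega$. Differentiating $\alpha_t\wedge(\omega+t\theta)=0$ gives $(\dot\alpha-f\theta)\wedge\omega=0$. Therefore, away from $\Sigma$,
\[
\dot\alpha^{0,1}=f\theta^{0,1}=-\bar\partial(fb).
\]
Near $z_i$ the function $fb$ is meromorphic of order at least $2\lfloor k_i/2\rfloor+1-k_i\ge0$, so $fb$ is smooth on all of $X$. Thus $\beta=\dot\alpha+d(fb)$ is closed and of type $(1,0)$, that is, holomorphic. Its absolute class is $p[\dot\alpha]$, so $\beta\in A$. Using \eqref{eq:Filip} once more,
\[
[fb|_\Sigma]=\widetilde\beta-[\dot\alpha]\in T\cap\ker p=W.
\]

It remains to compute $fb$ on $\Sigma$. If $k_i$ is even, then $fb$ and $Q(\alpha)$ both vanish at $z_i$. If $k_i=2j+1$, choose a coordinate with $\omega=z^{2j+1}dz$ and write $\alpha=(\lambda z^j+\cdots)\,dz$. Then $fb$ takes the value $\lambda^2/(j+1)$ at $z_i$, and so does $Q(\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
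Suppose that $[Q(\alpha)]=0$. Then the residue of $\alpha^2/\omega$ at $z_i$ is $\lambda(k_i+1)$ for a constant $\lambda$, and the residue theorem forces $\lambda=0$. Hence $\ord_{z_i}\alpha\ge\lceil k_i/2\rceil$ for all $i$, which means that $\alpha/\omega\in H^0(X,\mathcal O_X(E))$.

So the zero set of $[Q]$ has dimension at most $h^0(E)$. By Proposition~\ref{prop:Q} it is cut out of $V$ by $s$ homogeneous quadrics, so its dimension is at least $\dim V-s$. Together with Riemann--Roch, this gives
\[
s+h^0(E)\ge\dim V\ge r+h^0(K_X-E)-g=r+h^0(E)-1-\deg E.
\]
Thus $r\le s+1+\deg E$.
\end{proof}

\section{Proof of Theorem~\ref{thm:examples}}
We first record some basic facts about covers (see \cite{AW21}). If $\cM$ is a locus of covers of $\cN$, then $\cM$ is finite over the orbit closure of the base surface with its branch points marked. Hence $p(T\cM)$ is the pullback of $p(T\cN)$, the two ranks agree, and
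\begin{equation}\label{eq:covers}
0\le\rel(\cM)-\rel(\cN)\le\text{the number of branch points}.
\end{equation}

Let $\cQ$ be $\cQ(4,1,-1)$ if $g=4$ and $\cQ(4,4)$ if $g=5$. This stratum is nonempty \cite{MS93} and connected \cite{Lan08}, and it has dimension $g+1$. Let $(X,\omega_0)$ be the holonomy double cover of a surface in $\cQ$, with deck involution $J$. The quotient $X/J$ has genus $g-2$. The form $\omega_0$ has $g-1$ double zeros, and they make up exactly two orbits of $J$.

\begin{lemma}\label{lem:u}
There is a function $u\colon X\to\bP^1$ of degree $g-1$ with $u\circ J=-u$, whose poles are the zeros of $\omega_0$. The holomorphic forms negated by $J$ are spanned by $\omega_0$ and $u^2\omega_0$, and they have no common zero.
\end{lemma}

\begin{proof}
The quadratic differential has $g-3$ zeros of order four, so some nonzero holomorphic form on $X/J$ vanishes at all of them. Its pullback $\eta$ also vanishes at the fixed points of $J$, and hence at every zero of $\omega_0$. The function $u=\eta/\omega_0$ is negated by $J$, so it is not constant. Its poles are simple and lie among the zeros of $\omega_0$.

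The form $u^3\omega_0$ is $J$-invariant and has simple poles exactly at the poles of $u$. It descends to a form on $X/J$ with simple poles, and by the residue theorem there are at least two of them. So both orbits of zeros of $\omega_0$ consist of poles of $u$, and $\deg u=g-1$. Finally, $u^2\omega_0$ is holomorphic, is negated by $J$, and does not vanish at any zero of $\omega_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
The data consisting of a point of $\bP\cQ$ and an anti-invariant form $\omega$ on its double cover form an irreducible variety of dimension $g+2$. By Lemma~\ref{lem:u}, only finitely many members of each anti-invariant pencil have a multiple zero. Since $X$ has finitely many involutions, the open subset where $\omega$ has simple zeros maps to the principal stratum with finite fibers. Hence $\cE_g$ is an irreducible algebraic variety of dimension $g+2$.

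For $(X,\omega)$ in the image, $\omega$ is a multiple of $(u^2-t^2)\omega_0$ for some $t\ne0$. Its zero set is $\Sigma=u^{-1}(t)\cup u^{-1}(-t)$, and $J$ exchanges these two fibers. The anti-invariant subspace $H^1(X,\Sigma;\bC)^-$ therefore has dimension $4+(g-1)$.

Let $\Gamma\in H_1(X,\Sigma;\mathbb Z)$ be the full preimage under $u$ of a path from $-t$ to $t$. The trace of $\omega$ under $u$ is a holomorphic form on $\bP^1$, so it vanishes, and hence $\int_\Gamma\omega=0$. Thus $\widetilde\omega$ lies in the rational subspace
\[
S=\{\xi\in H^1(X,\Sigma;\bC)^-:\xi(\Gamma)=0\}.
\]
The function equal to $\pm1$ on $u^{-1}(\pm t)$ gives an anti-invariant class in $\ker p$ that is nonzero on $\Gamma$. So $\dim S=g+2$ and $p(S)=H^1(X;\bC)^-$.

In a period chart there are only countably many such subspaces $S$. By the Baire category theorem, each local irreducible component of $\cE_g$ lies in one of them, and it is open there because the dimensions agree. Hence $\cE_g$ is closed, irreducible and locally defined by real linear equations, so it is an invariant subvariety. The description of $S$ gives rank two and rel $g-2$.

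A component of $\widetilde\cQ(\kappa)$ in the principal stratum has rel $g-1$, because the involution acts freely on simple zeros. So $\cE_g$ is not standard. Suppose that it is a locus of covers of some $\cN$, of degree greater than one. All anti-invariant forms are then pullbacks, so by Lemma~\ref{lem:u} the covers are unbranched, and $\rel(\cN)=g-2$ by \eqref{eq:covers}. The base has genus two, or else $g=5$ and the base has genus three. In genus two the rel is at most one. In genus three, a rank two subvariety has rel at most two by \cite[Theorem~1.4]{Yang}. Both cases are impossible.
\end{proof}

The proof shows that $\cE_4$ and $\cE_5$ have codimension one in $\widetilde\cQ(2^3,-1^2)$ and $\widetilde\cQ(2^4)$ respectively.

\section{Proof of Theorem~\ref{thm:class}}
The hypothesis allows us to move the simple zeros of $\omega$ while keeping $X$ fixed. From this we obtain a map $X\to Y$ and a local system on $Y$ whose fibers give rel vectors. A dimension count then shows that the local system has rank one or that its monodromy is a reflection group.

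Take a surface with dense orbit in $\cM$. It does not cover a torus, since $r\ge2$, so we may choose a translation cover of maximal degree from it. The base is \emph{primitive}, meaning that it admits no further translation cover map of degree greater than one. The orbit closure of the base has rank $r$. It also satisfies the hypothesis of the theorem, because a zero of order $k$ lifts to zeros of order at least $k$. We may therefore assume that $\cM$ contains a dense orbit of primitive surfaces, and we must show that $\cM$ is standard or equal to $\cE_4$ or $\cE_5$.

We keep the notation of Section~\ref{sec:main}. Let $\Sigma_2$ be the set of multiple zeros, and put
\[
M=\sum_{k_i\ge2}k_iz_i,\qquad A_0=A\cap H^0(X,K_X(-M)),\qquad a=\dim A_0\ge2.
\]
Let $B\ge M$ be the base divisor of $A_0$, and let $Y$ be the normalization of the image of $X$ in $\bP(A_0^*)$. Write $g_Y$ for its genus. The induced map $\phi\colon X\to Y$ has degree $d$, say, and its set $\Br$ of branch values has $m$ elements. We can view $A_0$ as a base point free space of sections of a line bundle $L$ on $Y$, of some degree $e$. A nonzero $\omega'\in A_0$ then has divisor $B+\phi^*D_{\omega'}$, where $D_{\omega'}$ is the divisor of the corresponding section.

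Let $Y^\circ$ be obtained from $Y$ by removing $\Br$, $\phi(B)$ and the finitely many points where $Y\to\bP(A_0^*)$ fails to be an embedding. Let $A_0^\circ$ be the Zariski open set of $\omega'\in A_0$ for which $D_{\omega'}$ is reduced and contained in $Y^\circ$.

Let $\pi$ be the map from a neighborhood of $x$ in the stratum to the Teichm\"uller space of $(X,\Sigma_2)$. By \cite[Lemma~2.2]{Yang}, the tangent vectors that fix $X$ to first order are the classes $\widetilde\beta$ with $\ord_{z_i}\beta\ge k_i-1$ for all $i$. The proof of that lemma shows that $z_i$ is stationary exactly when $\ord_{z_i}\beta\ge k_i$. Hence
\[
\ker d\pi_x=\{\widetilde\beta:\beta\in H^0(X,K_X(-M))\},
\]
and by \eqref{eq:Filip} its intersection with $T$ has dimension $a$.

We now choose $x$. Off a nowhere dense analytic subset, $\cM$ is smooth, $a$ is locally constant, and the maps $\phi$ together with $\Br$ and $B$ form a holomorphic family of constant topological type. Take $x$ in this open set. By the constant rank theorem, $\pi$ maps a neighborhood of $x$ in $\cM$ submersively onto a submanifold, with fibers of dimension $a$. The fiber through $x$ consists of pairs $(X,\omega')$ with $\omega'\in A_0$. By dimension, it contains $(X,\omega')$ for \emph{every} $\omega'\in A_0$ near $\omega$. The open condition $\omega\in A_0^\circ$ is therefore dense. We impose it, and we also take $x$ to be primitive with dense orbit. Write $D=D_\omega$.

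Let $C\subset H^0(X,K_X^2(\Sigma_2))$ be the conormal space at $\pi(x)$ of the image submanifold. Let $N$ be the orthogonal complement of $A$ in $H^{1,0}(X)$ for the Hodge inner product.

\begin{lemma}\label{lem:conormal}
Let $\omega'\in A_0$ be close to $\omega$, and identify its zero set $\Sigma'$ with $\Sigma$ by continuity.
\begin{enumerate}
\item One has $[c]\in W$ if and only if $\sum_{z\in\Sigma'}c(z)\Res_z(q/\omega')=0$ for all $q\in C$.
\item One has $\omega\eta\in C$ for all $\eta\in N$.
\item If $q\in H^0(X,K_X^2(\Sigma'))$ has zero trace under $\phi$, then $\sum_{z\in\Sigma'}c(z)\Res_z(q/\omega')=0$ for all $[c]\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
At $(X,\omega')$, a tangent vector $[\theta]$ deforms the pointed surface $(X,\Sigma')$ by the Beltrami differential $\theta^{0,1}/\omega'$. Up to a universal constant, its pairing with $q\in H^0(X,K_X^2(\Sigma'))$ is therefore
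\[
\frac1{2\pi i}\int_X\frac q{\omega'}\wedge\theta.
\]
For $[\theta]=[c]$ this equals $\sum_zc(z)\Res_z(q/\omega')$ by Stokes' theorem. See \cite[Lemmas~3.1 and~3.2]{Yang} for both facts.

The condition in (1) thus says that $d\pi[c]\in d\pi(T)$, which holds if $[c]\in W$. Conversely, it implies that $[c]=\xi+\widetilde\beta$ with $\xi\in T$ and $\beta$ holomorphic. Applying $p$ gives $\beta\in A$, so $[c]\in T$ by \eqref{eq:Filip} at $(X,\omega')$.

Part (2) holds because $\eta$ has zero cup product with $p(T)=A\oplus\overline A$.

For (3), note that near $(X,\omega')$ in $\cM$, the pointed surface $(X,\Sigma')$ is obtained by pulling back the complex structure of $(Y,\Br\cup\phi(\Sigma'))$ under a fixed topological cover. The codifferential of this map between Teichm\"uller spaces is the trace. So $q$ annihilates $T$, and in particular $W$.
\end{proof}

Let $\bL=\phi_*\bC$ be the permutation local system on $Y^\circ$, with the bilinear form $v\cdot v'=\sum_{j=1}^dv_jv_j'$ and the invariant vector $\mathbf1=(1,\ldots,1)$. A meromorphic one form $\nu$ on $X$ is an $\bL$-valued form $(\nu_1,\ldots,\nu_d)$ on $Y^\circ$, where $\nu_j$ is its restriction to the $j$-th sheet. Let $U\subset\bL$ be the smallest local subsystem defined over $\mathbb R$ in which $\omega$ takes values, and let $\ell$ be its rank. Write $H_U$ for the space of $U$-valued holomorphic forms on $X$, and $r_U=\dim H_U$.

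\begin{proposition}\label{prop:U}
\leavevmode
\begin{enumerate}
\item For $q\in C$, the form $q/\omega$ takes values in $U^\perp$.
\item For $y\in D$, each $c\in U_y$, extended by zero to $\Sigma$, satisfies $[c]\in W$.
\item One has $A_0\subset H_U\subset A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widehat U\subset\bL$ consist of the flat local sections $c$ with $c\cdot(q/\omega)\equiv0$ for all $q\in C$. By analytic continuation this is a local system. It does not change if $\omega$ is replaced by another nonzero element of $A_0$, since ratios of such forms are functions on $Y$.

Let $y\in D$, and let $c$ be supported on $\phi^{-1}(y)$. We claim that
\begin{equation}\label{eq:UW}
[c]\in W\iff c\in\widehat U_y.
\end{equation}
By Lemma~\ref{lem:conormal}(1), the right side implies the left. Conversely, suppose $[c]\in W$. For $\omega'$ near $\omega$, let $y'$ be the point of $D_{\omega'}$ near $y$. The form $c\cdot(q/\omega')$ has zero residue at $y'$, so $c\cdot(q/\omega)$ vanishes at $y'$ whenever $y'\ne y$. The points $y'$ fill a neighborhood of $y$, which proves \eqref{eq:UW}. In particular $\widehat U$ is defined over $\mathbb R$, because $W$ is.

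Next we show that $\omega$ takes values in $\widehat U$. Choose $\alpha\in A_0$ with $D_\alpha$ disjoint from $D$, and let $c=Q(\alpha)$. Then $c(z)=\Res_z(\alpha^2/\omega)$, and $c$ is supported on $\phi^{-1}(D)$. Its values sum to zero, and $[c]\in W$ by Proposition~\ref{prop:Q}. Its restriction $c_y$ to the fiber over $y\in D$ is a nonzero multiple of $(\alpha_1(y),\ldots,\alpha_d(y))$. It suffices to prove that $c_y\in\widehat U_y$. Indeed, the same statement for all nearby $\omega'$ then shows that $\alpha$, and hence $\omega$, takes values in $\widehat U$.

If $a=2$, then $D$ is a single point and \eqref{eq:UW} applies. Suppose $a\ge3$, so that $e\ge2$. Lemma~\ref{lem:conormal}(1) gives
\begin{equation}\label{eq:abel}
\sum_{y'\in D_{\omega'}}\Res_{y'}\bigl(c_{y'}\cdot(q/\omega')\bigr)=0\qquad(q\in C)
\end{equation}
for $\omega'$ near $\omega$, where the vectors $c_{y'}$ are obtained by parallel transport. By analytic continuation, \eqref{eq:abel} persists along every path in $A_0^\circ$.

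Let $I$ be the set of triples $(\omega',y_1',y_2')$ with $\omega'\in A_0^\circ$ and $y_1',y_2'$ distinct points of $D_{\omega'}$. It is a dense Zariski open subset of a vector bundle over the complement of the diagonal in $Y^\circ\times Y^\circ$. Hence $I$ is connected and $\pi_1(I)\to\pi_1(Y^\circ\times Y^\circ)$ is onto. A general tangent hyperplane to the image of $Y$ cuts out a divisor contained in $Y^\circ$ that is reduced except for one double point $y_*$.

Fix distinct points $y_1,y_2\in D$ and arbitrary paths in $Y^\circ$ from them to a small disc around $y_*$. We can move $(\omega,y_1,y_2)$ within $I$ to a triple close to this tangent hyperplane, so that the two points follow the chosen homotopy classes. Let $c_1,c_2$ be the resulting flat sections over the disc. Now let the two points collide at a point $y$ near $y_*$, and multiply \eqref{eq:abel} by $y_1'-y_2'$, computed in a local coordinate. The terms from the other points tend to zero. The sum of the two remaining terms tends to a nonzero multiple of the value of $(c_1-c_2)\cdot(q/\omega)$ at $y$. This value therefore vanishes for all $y$ near $y_*$, so $c_1-c_2\in\widehat U$.

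Since the points and paths were arbitrary, the images of the vectors $c_y$ in $\bL/\widehat U$ are the values of one global flat section. The monodromy is finite and transitive on the sheets, so this section is the image of $\lambda\mathbf1$ for a constant $\lambda$. If $\mathbf1\in\widehat U$, then $c_y\in\widehat U_y$ for all $y\in D$. Otherwise $\widehat U\subset\mathbf1^\perp$, so $0=\sum_zc(z)=\lambda de$, and again $c_y\in\widehat U_y$.

We conclude that $U\subset\widehat U$, which gives (1) and (2). By (1) and Lemma~\ref{lem:conormal}(2), every $\eta\in N$ takes values in $U^\perp$. As $U$ is real, $H_U$ is then orthogonal to $N$ for the Hodge inner product, so $H_U\subset A$. Finally, each form in $A_0$ is $\omega$ times a function on $Y$, so $A_0\subset H_U$.
\end{proof}

Put $\epsilon=1$ if $\mathbf1\in U$, and $\epsilon=0$ otherwise, in which case $U\subset\mathbf1^\perp$. If $g_Y=0$, then $\omega$ has zero trace, so $\epsilon=0$ by the minimality of $U$.

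Let $\pr\colon\bL\to U$ be the orthogonal projection. It acts on meromorphic functions and forms on $X$, locally over $Y$. It commutes with differentiation, and it preserves holomorphy because it preserves boundedness and square integrability. Define
\[
\cZ=\{\pr(q/\omega):q\in H^0(X,K_X^2(\Sigma))\},\qquad P=\Br\cup\phi(\Sigma).
\]
If $\sigma=\pr(q/\omega)$, then $\sigma\cdot\omega=(q/\omega)\cdot\omega$ is the trace of $q$. It is integrable, so it lies in $H^0(Y,K_Y^2(P))$.

\begin{proposition}\label{prop:inj}
The map $\cZ\to H^0(Y,K_Y^2(P))$ given by $\sigma\mapsto\sigma\cdot\omega$ is injective.
\end{proposition}

\begin{proof}
Let $\sigma=\pr(q/\omega)$, where $q$ has zero trace. For $\omega'\in A_0$ near $\omega$, the differential $q'=q\omega/\omega'$ has zero trace and has at most simple poles, all at zeros of $\omega'$.

Fix $y\in D$ and a flat section $c$ of $U$ near $y$. Choose a coordinate $t$ and a trivialization of $L$ near $y$, and let $F_0$ and $F$ be the functions representing $\omega$ and $\omega'$. Then $F_0^2\,(c\cdot\sigma)=H(t)\,dt$ with $H$ holomorphic, and $c\cdot(q'/\omega')=H\,dt/F^2$. By Lemma~\ref{lem:conormal}(3) and Proposition~\ref{prop:U}(2), this form has no residue at the simple zero $y'$ of $F$ near $y$. Equivalently,
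\[
H'(y')F'(y')=H(y')F''(y').
\]
For fixed $y'$ this equation is linear in $F$, so it holds for every section in $A_0$ that vanishes at $y'$.

If $a\ge3$, then at a general $y'$ some section vanishes to order exactly two. Hence $H=0$ for every $c$, and $\sigma=0$.

If $a=2$, then $Y=\bP^1$, and we can choose an affine coordinate and a trivialization for which the sections are the polynomials of degree at most one. Then $H'=0$ for every $c$, so $F_0^2\sigma/dt$ is a global flat section of $U$. Since $\epsilon=0$, it vanishes.
\end{proof}

Fix a base point in $Y^\circ$, and identify $U$ with its fiber there. Let $v_j$ be the image under $\pr$ of the $j$-th standard basis vector, so that $\nu_j=\nu\cdot v_j$ for every $U$-valued form $\nu$. The set $\Omega=\{v_1,\ldots,v_d\}$ is a single monodromy orbit of real vectors, and it spans $U$.

The forms $\omega_1,\ldots,\omega_d$ are distinct. Otherwise $\omega$ would descend to the intermediate cover whose function field is generated over $\bC(Y)$ by $\omega/dt$, for a nonconstant $t\in\bC(Y)$, and $x$ would not be primitive. So the $v_j$ are distinct, and we may identify $\Omega$ with the fiber of $\phi$. In particular, the monodromy group $G$ of $\phi$ acts faithfully on $U$. Write $\gamma_y\in G$ for the local monodromy at $y\in Y$.

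\begin{proposition}\label{prop:count}
Suppose that $\ell\ge2$, and put $\rho=r_U-2$. Then $Y=\bP^1$, $e=1$, each $\gamma_y$ with $y\in\Br$ is a reflection of $U$, and
\[
m=2\ell+4+2\rho,\qquad\deg B\le2\rho.
\]
\end{proposition}

\begin{proof}
We estimate $\dim\cZ$ from below. Write $k_z$ for the order of $\omega$ at $z\in\Sigma$. The forms $q/\omega$ are all the forms with poles of order at most $k_z+1$ at the points $z\in\Sigma$. Their polar parts are subject only to the residue theorem. For $y\in\phi(\Sigma)$, let $\delta_y$ be the dimension of the image under $\pr$ of the space of such polar parts over $y$. The holomorphic elements of $\cZ$ form $H_U$, so
\[
\dim\cZ\ge r_U+\sum_{y\in\phi(\Sigma)}\delta_y-\epsilon.
\]
Here the residue theorem costs nothing when $\epsilon=0$, since $\pr$ then kills the pullback of a simple pole at a point of $D$.

The projection $\pr$ is self-adjoint for the residue pairing between polar parts and holomorphic functions. So $\delta_y$ is the dimension of the image of the $U$-valued holomorphic functions near $\phi^{-1}(y)$ in $\bigoplus_z\mathcal O_{X,z}/\mathfrak m_z^{k_z+1}$, where $z$ runs over $\Sigma\cap\phi^{-1}(y)$. Define $\rho_y$ to be the dimension of the image of the $U$-valued holomorphic forms near $\phi^{-1}(y)$ in $\bigoplus_zK_{X,z}/\mathfrak m_z^{k_z}K_{X,z}$. Define $\tau_y$ to be the rank of the evaluation map from the invariants $U^{\gamma_y}$ to functions on $\Sigma\cap\phi^{-1}(y)$. Each $U$-valued form has a local $U$-valued primitive, and differentiation kills the locally constant functions $U^{\gamma_y}$. Hence
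\[
\delta_y\ge\rho_y+\tau_y.
\]

For $y\in D$ we have $\rho_y=\tau_y=\ell$. For $y\in\phi(B)\setminus\Br$ we have $\tau_y\ge1$, because no $v_j$ is zero. By Proposition~\ref{prop:U}(3), $A_0$ is the space of forms in $H_U$ that vanish along $B$, so $\sum_{y\in\phi(B)}\rho_y\ge r_U-a$. Writing $m'=|\phi(B)\setminus\Br|$, we obtain from Proposition~\ref{prop:inj}
\begin{equation}\label{eq:first}
2r_U-a+2\ell e+m'-\epsilon\le\dim\cZ\le3g_Y-3+m+e+m'.
\end{equation}

Since $U$ is real, the $U$-valued part of $H^1(X;\bC)$ has dimension $2r_U$. It is the first cohomology of the direct image of $U$ on $Y$, whose zeroth and second cohomology groups have dimension $\epsilon$. Computing the Euler characteristic gives
\begin{equation}\label{eq:second}
m\le\sum_{y\in\Br}\operatorname{codim}U^{\gamma_y}=2r_U-2\epsilon-\ell(2g_Y-2),
\end{equation}
where the inequality uses that $G$ acts faithfully. Combining \eqref{eq:first} and \eqref{eq:second},
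\begin{equation}\label{eq:key}
(2\ell-1)e+\epsilon\le a-(2\ell-3)(g_Y-1).
\end{equation}

If $g_Y\ge1$, then $e\ge a$, and \eqref{eq:key} gives $3a\le a$, which is absurd. So $g_Y=0$ and $\epsilon=0$. Now $e\ge a-1$, and \eqref{eq:key} gives $(\ell-1)(a-2)\le0$. Thus $a=2$ and $e=1$. Equality then holds in \eqref{eq:key}, and hence in every estimate above. In particular, each $\gamma_y$ with $y\in\Br$ is a reflection, $m=2r_U+2\ell$, and $\sum_{y\in\phi(B)}\rho_y=\rho$. Moreover $\tau_y=1$ on $\phi(B)\setminus\Br$ and $\tau_y=0$ on $\phi(B)\cap\Br$.

It remains to show that the part of $B$ over $y\in\phi(B)$ has degree at most $2\rho_y$. Suppose first that $y\notin\Br$. The vectors $v_j$ of the sheets through zeros over $y$ are proportional, and they have the same length. So there are at most two such zeros, and they have the same order $k$. The forms $H(t)v_j\,dt$ have arbitrary jets on the $j$-th sheet, so $\rho_y\ge k$.

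Suppose now that $y\in\Br$. If the $j$-th sheet passes through a zero, then $v_j$ is orthogonal to $U^{\gamma_y}$, so $\gamma_yv_j=-v_j$. There is thus a single zero $z$ over $y$, at which the sheets $\pm v_j$ meet. In a coordinate $\zeta$ at $z$ with $\phi=\zeta^2$, the $U$-valued holomorphic forms restrict to exactly the forms $H(\zeta^2)\,d\zeta$. Hence $k_z$ is even and $\rho_y=k_z/2$.
\end{proof}

The remaining ingredient concerns finite reflection groups. We use their classification, and the fact that the stabilizer of a nonzero vector is a proper parabolic subgroup \cite[Chapters~1 and~2]{Hum90}.

\begin{lemma}\label{lem:groups}
Let $G\subset O(\ell)$ be a finite irreducible group with $\ell\ge2$. Suppose that $G$ is generated by reflections $\gamma_1,\ldots,\gamma_m$ whose product is the identity, where $m=2\ell+4+2\rho$ and $\rho\ge0$. Let $\Omega$ be a nonzero orbit with $d$ points, on which $\gamma_i$ acts as a product of $t_i$ disjoint transpositions. If $\sum_it_i\le3d+2\rho$, then one of the following holds.
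\begin{enumerate}
\item[(i)] $\Omega$ is the vertex set of a regular simplex.
\item[(ii)] $\Omega$ consists of an orthogonal basis and its negative.
\item[(iii)] $\rho=0$, $\Omega$ is the vertex set of a regular hexagon or of a three-dimensional cube, and exactly two of the $\gamma_i$ fix no vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (i) and (ii) fail, and let $G_0$ be the stabilizer of a point of $\Omega$. The proportion $\mu_i=2t_i/d$ of points moved by $\gamma_i$ equals the proportion of conjugates of $\gamma_i$ that lie outside $G_0$. Since every $t_i$ is at least one, the hypothesis implies that
\begin{equation}\label{eq:six}
\text{any $2\ell+4$ of the numbers $\mu_i$ have sum at most $6$.}
\end{equation}

Suppose first that all reflections in $G$ are conjugate, so that $\mu_i\le3/(\ell+2)$. Counting reflections in parabolic subgroups, and omitting those that give (i) or (ii), yields the following lower bounds for $\mu_i$:
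\[
\begin{array}{c|c|c|c|c}
\mathsf A_2&\mathsf A_\ell\ (\ell\ge3)&\mathsf D_4&\mathsf D_\ell\ (\ell\ge5)&\mathsf I_2(n)\ (n\ge5\text{ odd})\\ \hline
1&\dfrac{4(\ell-1)}{\ell(\ell+1)}&\dfrac34&\min\Bigl\{\dfrac12,\dfrac{4\ell-7}{\ell(\ell-1)}\Bigr\}&\dfrac{n-1}{n}
\end{array}
\]
\[
\begin{array}{c|c|c|c|c}
\mathsf E_6&\mathsf E_7&\mathsf E_8&\mathsf H_3&\mathsf H_4\\ \hline
16/36&27/63&57/120&10/15&45/60
\end{array}
\]
For $\mathsf A_\ell$ the extreme case is $G_0=\mathsf A_1\times\mathsf A_{\ell-2}$. For $\mathsf D_\ell$ it is $\mathsf A_{\ell-1}$ or $\mathsf A_1\times\mathsf D_{\ell-2}$. In the second table the extreme cases are $\mathsf D_5$, $\mathsf E_6$, $\mathsf E_7$, $\mathsf I_2(5)$ and $\mathsf H_3$. Every entry exceeds $3/(\ell+2)$, a contradiction.

The other groups have two classes of reflections. For each class there is a sign character that is $-1$ on that class and $1$ on the other. So each class occurs among the $\gamma_i$ a positive even number of times.

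If $G=\mathsf F_4$, then $G_0$ contains at most six of the twelve reflections in each class, and at most three in one of the classes. So all $\mu_i$ are at least $1/2$ and some are at least $3/4$, contradicting \eqref{eq:six}.

If $G=\mathsf I_2(n)$ with $n$ even, then $G_0$ is nontrivial by \eqref{eq:six}. So $\Omega$ is a regular $n$-gon, and $n\ge6$ because (ii) fails. Let $m_1\ge2$ be the number of $\gamma_i$ that fix no vertex. Then
\[
\sum_it_i=(4+\rho)(n-2)+m_1\ge3n+(n-6)+4\rho+(m_1-2).
\]
Hence $n=6$, $\rho=0$ and $m_1=2$, which is (iii).

Finally, let $G=\mathsf B_\ell$ with $\ell\ge3$. At least two of the $\gamma_i$ are sign changes. The others map to transpositions that generate $S_\ell$ and have trivial product, so there are at least $2\ell-2$ of them by Riemann--Hurwitz. Since (ii) fails, $G_0$ is conjugate into $S_j\times\mathsf B_{\ell-j}$ for some $2\le j\le\ell$. Therefore
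\[
\mu_i\ge\frac j\ell\ \text{ for sign changes},\qquad
\mu_i\ge\frac{j(4\ell-3j-1)}{2\ell(\ell-1)}\ \text{ otherwise}.
\]
Apply \eqref{eq:six} to two sign changes, $2\ell-2$ reflections of the other class, and any four more.

If $j<\ell$, both lower bounds are at least $2/\ell$, so the sum is at least $\bigl(j(4\ell-3j+1)+8\bigr)/\ell$. This expression is concave in $j$. Its values $8-2/\ell$ at $j=2$ and $\ell+1+8/\ell$ at $j=\ell$ both exceed $6$, a contradiction.

If $j=\ell$, the lower bounds are $1$ and $1/2$, and the sum is at least $\ell+3$. So $\ell=3$ and equality holds for every choice. This forces $G_0$ to be conjugate to $S_3$, with exactly two sign changes among the $\gamma_i$. Thus $\Omega$ is a cube and $\sum_it_i=24+4\rho$. Hence $\rho=0$, and (iii) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Suppose first that $\ell\ge2$, and apply Proposition~\ref{prop:count}. Let $\gamma_1,\ldots,\gamma_m$ be the local monodromies, chosen to generate $G$ with trivial product, and define $t_i$ and $\mu_i$ as above. We have $2g-2=d+\deg B$, so Riemann--Hurwitz gives
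\begin{equation}\label{eq:RH}
\sum_it_i=3d+\deg B\le3d+2\rho.
\end{equation}

We check that $G$ is irreducible. It has no invariant vector in $U$. If it were reducible, it would be a product of at least two irreducible reflection groups $G_b$, acting on summands $U_b$, and $\Omega$ would be the product of its projections $\Omega_b$. The projection of $\omega$ to $U_b$ is nonzero by the minimality of $U$. It descends to the intermediate cover $X_b\to\bP^1$ with fiber $\Omega_b$, and it vanishes on the whole fiber over $D$. Hence $2g(X_b)-2\ge|\Omega_b|$. By Riemann--Hurwitz, the $\mu_i$ with $\gamma_i\in G_b$ then have sum at least $6$. This gives $\sum_it_i\ge6d$. Also, the product structure gives $t_i\ge2$ for all $i$, so $\sum_it_i>4\rho$. The average of these two bounds contradicts \eqref{eq:RH}.

Thus one of the cases of Lemma~\ref{lem:groups} holds. If instead $\ell=1$, then either $d=1$, or $\Omega=\{\pm v\}$ and we are in case (ii).

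If $d=1$, then $H_U=H^0(X,K_X)$. The same is true in case (i), where $U=\mathbf1^\perp$ and $Y=\bP^1$. By Proposition~\ref{prop:U}(3), $\cM$ has rank $g$, so it is standard by \cite[Theorem~1.1]{MW18}.

In cases (ii) and (iii), the map $-1$ preserves $\Omega$ and commutes with $G$. It defines an involution $J$ of $X$ over $Y$ that negates every $U$-valued form, including $\omega$.

In case (ii), $U$ is the full anti-invariant part of $\bL$. Proposition~\ref{prop:U}(3) gives $H^1(X;\bC)^-\subset p(T)$. By Proposition~\ref{prop:U}(1), the form $q/\omega$ is $J$-invariant for every $q\in C$. Lemma~\ref{lem:conormal}(1) then shows that $[c]\in W$ for every anti-invariant function $c$ on $\Sigma$. Thus $\dim\cM\ge\dim H^1(X,\Sigma;\bC)^-$. On the other hand, $x$ lies in a component of some $\widetilde\cQ(\kappa)$ of exactly this dimension. That component contains $\cM$, because $x$ has dense orbit. So the two are equal.

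In case (iii), $\rho=0$ gives $B=0$ and $d=2g-2$. So $g=4$ for the hexagon, $g=5$ for the cube, and $\ell=g-2$. Let $y_0$ be one of the two branch values whose monodromy fixes no vertex, and choose $\omega_0\in A_0$ with $D_{\omega_0}=y_0$. This anti-invariant form has $g-1$ double zeros. The fixed points of $J$ correspond to the pairs $\{\pm v\}\subset\Omega$ that are exchanged by a local monodromy. For the hexagon there is one such pair over each of the two special branch values, and no other. For the cube there are none. Hence $(X,\omega_0)$ is the holonomy double cover of a surface in $\cQ(4,1,-1)$ or $\cQ(4,4)$ respectively. So $x\in\cE_g$, and therefore $\cM\subset\cE_g$. Finally, $U\subset\mathbf1^\perp$, so Proposition~\ref{prop:U}(2) gives $s\ge\ell=g-2$. Thus $\dim\cM\ge g+2$, and $\cM=\cE_g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:principal}]
Theorem~\ref{thm:class} provides a base $\cN$ of rank $r$, in some genus $g_0\ge r$. A translation surface covered by one with simple zeros has simple zeros, so $\cN$ lies in a principal stratum. This gives (1). The rel of $\cN$ is $2r-3$ for a stratum, $g_0-1$ for a component of $\widetilde\cQ(2^a,-1^b)$, and $g_0-2\ge2$ for $\cE_4$ and $\cE_5$.

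By \eqref{eq:covers}, $\rel(\cM)\ge\rel(\cN)$. So $\rel(\cM)=r-1$ if and only if both rels equal $r-1$. By the list above, $\rel(\cN)=r-1$ exactly when $\cN$ is the hyperelliptic locus of genus $r$, which for $r=2$ is all of $\cH(1,1)$. This proves (2).

For (3), if the covers have degree one, the list gives $\rel(\cM)\le g-1$. Otherwise Riemann--Hurwitz allows at most $2g-4g_0+2$ branch points. Since $\rel(\cN)\le2g_0-3$, \eqref{eq:covers} gives $\rel(\cM)\le2g-2g_0-1\le2g-2r-1$.
\end{proof}

We finish with the examples that show the bounds are sharp.

\begin{remark}\label{rem:sharp}
Suppose that each odd order occurs an even number of times among $k_1,\ldots,k_n$, and let $2b$ be the number of odd $k_i$. On $\bP^1$, consider quadratic differentials with a zero of order $k-1$ for each even order $k$, a zero of order $2k$ for each pair of odd orders $k$, and enough simple poles to make the total degree $-4$. Their holonomy double covers form a hyperelliptic locus in $\cH(k_1,\ldots,k_n)$ of rank $g$ and rel $b$. Since $1+\sum_i\lfloor k_i/2\rfloor=g-b$, equality holds in Theorem~\ref{thm:main}. Taking $\cH(k)$ for even $k$ and $\cH(k,k)$ for odd $k$ shows that any universal bound $\rk\le\rel+1+\sum_if(k_i)$ must have $f(k)\ge\lfloor k/2\rfloor$ for all $k$.

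For Corollary~\ref{cor:principal}(3), suppose first that $2\le r\le g/2$. Double covers of surfaces in $\cH(1^{2r-2})$, branched over $2g-4r+2$ freely moving points, give rank $r$ and rel $2g-2r-1$. If $g/2<r<g$, the stratum $\cQ(2^{g-1},-1^{4r-2g+2})$ of genus $g-r$ is nonempty \cite{MS93}, and its holonomy double covers give rank $r$ and rel $g-1$.
\end{remark}

\begin{thebibliography}{EMMW20}

\bibitem[Api18]{Api18}
P.~Apisa, \emph{$\mathrm{GL}_2\mathbb R$ orbit closures in hyperelliptic components of strata}, Duke Math. J. \textbf{167} (2018), 679--742.

\bibitem[AW21]{AW21}
P.~Apisa and A.~Wright, \emph{Marked points on translation surfaces}, Geom. Topol. \textbf{25} (2021), 2913--2961.

\bibitem[AW23]{AW23}
P.~Apisa and A.~Wright, \emph{High rank invariant subvarieties}, Ann. of Math. (2) \textbf{198} (2023), 657--726.

\bibitem[AN20]{AN20}
D.~Aulicino and D.-M.~Nguyen, \emph{Rank 2 affine manifolds in genus 3}, J. Differential Geom. \textbf{116} (2020), 205--280.

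\bibitem[Ben23]{Ben23}
F.~Benirschke, \emph{Totally geodesic subvarieties of the moduli space of curves and linear systems}, arXiv:2310.05345.

\bibitem[DR21]{DR21}
V.~Delecroix and J.~R\"uth, \emph{A new orbit closure in genus 8?}, arXiv:2110.05407.

\bibitem[Don93]{Don93}
R.~Donagi, \emph{Decomposition of spectral covers}, Ast\'erisque \textbf{218} (1993), 145--175.

\bibitem[EMMW20]{EMMW20}
A.~Eskin, C.~T.~McMullen, R.~E.~Mukamel and A.~Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. \textbf{33} (2020), 1039--1086.

\bibitem[EM18]{EM18}
A.~Eskin and M.~Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\mathbb R)$ action on moduli space}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{127} (2018), 95--324.

\bibitem[EMM15]{EMM15}
A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\mathbb R)$ action on moduli space}, Ann. of Math. (2) \textbf{182} (2015), 673--721.

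\bibitem[Fil16a]{FilipKZ}
S.~Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. \textbf{205} (2016), 617--670.

\bibitem[Fil16b]{FilipMHS}
S.~Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. (2) \textbf{183} (2016), 681--713.

\bibitem[Gri76]{Gri76}
P.~A.~Griffiths, \emph{Variations on a theorem of Abel}, Invent. Math. \textbf{35} (1976), 321--390.

\bibitem[Hum90]{Hum90}
J.~E.~Humphreys, \emph{Reflection Groups and Coxeter Groups}, Cambridge University Press, 1990.

\bibitem[KW22]{KW22}
J.~Kahn and A.~Wright, \emph{Hodge and Teichm\"uller}, J. Mod. Dyn. \textbf{18} (2022), 149--160.

\bibitem[Lan08]{Lan08}
E.~Lanneau, \emph{Connected components of the strata of the moduli spaces of quadratic differentials}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{41} (2008), 1--56.

\bibitem[MS93]{MS93}
H.~Masur and J.~Smillie, \emph{Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms}, Comment. Math. Helv. \textbf{68} (1993), 289--307.

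\bibitem[McM07]{McM07}
C.~T.~McMullen, \emph{Dynamics of $\mathrm{SL}_2(\mathbb R)$ over moduli space in genus two}, Ann. of Math. (2) \textbf{165} (2007), 397--456.

\bibitem[MMW17]{MMW17}
C.~T.~McMullen, R.~E.~Mukamel and A.~Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. (2) \textbf{185} (2017), 957--990.

\bibitem[MW18]{MW18}
M.~Mirzakhani and A.~Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math. J. \textbf{167} (2018), 1--40.

\bibitem[SY26]{SY26}
P.~Saldin and R.~Yang, \emph{Rank 2 affine invariant subvarieties in $\cH(6)$}, arXiv:2608.02855.

\bibitem[Yan26]{Yang}
R.~Yang, \emph{Rank and rel in strata of Abelian differentials}, arXiv:2611.25118.

\end{thebibliography}
\end{document}
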